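\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainresult}{Main result}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\W}{\mathcal W}
\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}
\newcommand{\sA}{\mathsf A}\newcommand{\sX}{\mathsf X}\newcommand{\I}{\mathrm I}
\newcommand{\fg}{\mathfrak g}\newcommand{\fe}{\mathfrak e}\newcommand{\fd}{\mathfrak d}
\newcommand{\om}{\omega}\newcommand{\eps}{\varepsilon}\newcommand{\lx}{\lessapprox}
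\newcommand{\jb}[1]{\langle #1\rangle}\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Global well-posedness of the three-dimensional cubic wave equation with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that the renormalized defocusing cubic wave equation on $\T^3$, started from rest and driven by space-time white noise, has a global solution. The solution is the limit in probability of the Galerkin approximations. The equation has no damping, so the Gibbs measure is not invariant.

The local theory compares two solutions directly and uses no para-controlled ansatz. The global theory dominates the law of the truncated solution at time $t$ by a $\Phi^4_3$-measure at temperature $t$. The losses in this comparison are removed by coupling different truncations.
\end{abstract}
\maketitle
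\tableofcontents

\section{Introduction}

We study the stochastic wave equation
\begin{equation}\label{eq:formal}
(\partial_t^2+1-\Delta)u+u^3-\infty\cdot u=\sqrt2\,\xi,\qquad (u,\partial_tu)|_{t=0}=0,
\end{equation}
on $[0,\infty)\times\T^3$. Here $\xi$ is space-time white noise and $\infty\cdot u$ is a renormalization.

\begin{mainresult}[Formal version]
Equation \eqref{eq:formal} has a global solution, which is unique in a natural class.
\end{mainresult}

The theory of singular wave equations has a local and a global part, and the second is much less developed. We review them in turn.

Gubinelli, Koch, and Oh proved local well-posedness with white noise forcing for polynomial nonlinearities on $\T^2$ \cite{GKO18} and for the quadratic nonlinearity on $\T^3$ \cite{GKO24}. Cubic nonlinearities on $\T^3$ were first reached with some smoothing. For a Hartree potential of order $\beta$, Oh, Okamoto, and Tolomeo \cite{OOT} treated $\beta>1$ and Bringmann \cite{Bri} treated $\beta>0$. Oh, Wang, and Zine \cite{OWZ} solved \eqref{eq:formal} locally with $\xi$ replaced by $\jb\nabla^{-\alpha}\xi$, $\alpha>0$. Bringmann, Deng, Nahmod, and Yue \cite{BDNY} removed the smoothing for the unforced equation with Gibbs initial data, using a para-controlled ansatz and random tensors. See \cite{Liu} for recent work on damped equations with stronger dispersion.

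The global results in \cite{Bri,BDNY,Liu,OOT} come from Bourgain's argument \cite{Bou}, which Bringmann \cite{Bri} extended to Gibbs measures that are singular with respect to the Gaussian free field. This argument needs an invariant measure, and few alternatives are known; see the discussion in \cite{Tol23}. In \eqref{eq:formal} the noise keeps heating the system, and the variance of each mode of the linear solution grows linearly in time.

Without an invariant measure, one usually subtracts an explicit stochastic term and estimates the energy of the remainder. On $\T^3$ this works for $\alpha>1/2$ \cite{BT}, where no renormalization is needed. In two dimensions, the cubic equation with white noise only just misses the energy space, and it was solved globally by the $I$-method \cite{GKOT,Tol21}. Global well-posedness on $\T^3$ for $0<\alpha\le1/2$ was raised as a problem in \cite[Remark 1.6]{OWZ}. We treat the endpoint $\alpha=0$, where even a local theory does not seem to be in the literature. Here the remainder is expected to stay below $H^{1/2}$, no matter how many explicit terms are subtracted.

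\subsection{Main results and methods}

Let $\om=\jb\nabla$ and $\om_n=\jb n$, and let $\Pi_N$ project onto the frequencies $|n|_\infty\le N$. Let $z$ solve $(\partial_t^2+\om^2)z=\sqrt2\xi$ with zero data. For dyadic $N$, put
\[
\sigma_N(t)=\E(\Pi_Nz(t,x))^2,\qquad
\gamma_N=6\sum_{\substack{n_1+n_2+n_3=0\\|n_j|_\infty\le N}}\om_{n_1}^{-2}\om_{n_2}^{-2}\om_{n_3}^{-2},
\]
and
\[
b_N(u)=(\Pi_Nu)^3-3\sigma_N(t)\Pi_Nu+t^2\gamma_N\Pi_Nu .
\]
The Galerkin approximation $u_N=\Pi_Nu_N$ solves
\begin{equation}\label{eq:N}
(\partial_t^2+\om^2)u_N+\Pi_Nb_N(u_N)=\sqrt2\,\Pi_N\xi,\qquad (u_N,\partial_tu_N)|_{t=0}=0.
\end{equation}
For fixed $N$, it is global by the energy estimate.

\begin{theorem}[Global well-posedness]\label{thm}
There is an adapted process $u$ with the following properties for all $T,s>0$.
\begin{enumerate}[(i)]
\item As $N\to\infty$, $u_N-\Pi_Nz$ converges to $u-z$ in probability in
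\[
C([0,T];\cC^{-s})\cap C^1([0,T];H^{-1-s}).
\]
In particular, $u_N\to u$ in probability in $C([0,T];H^{-1/2-s})$.
\item Almost surely, $b_\infty(u)=\lim_{K\to\infty}b_K(u)$ exists as a space-time distribution, and $u$ solves $(\partial_t^2+\om^2)u+b_\infty(u)=\sqrt2\xi$ with zero data in the Duhamel sense.
\item Almost surely, $u$ is regular on $[0,T]$ in the sense of Definition \ref{def:regular}, and it is the only regular solution.
\end{enumerate}
\end{theorem}

\begin{remark}
We treat only zero initial data and the approximation \eqref{eq:N}, and we obtain no useful growth rate in time. The method does not reach the other cubic problem listed as open in \cite{Bri}, the Schr\"odinger equation on $\T^3$.
\end{remark}

The proof has four ingredients.
\begin{enumerate}[(i)]
\item \emph{A moving Gibbs measure.} We compare the law of $u_N$ at time $t$ with a Gibbs measure at temperature $t$. A form of Jarzynski's identity \cite{Jar} bounds the density by the exponential of a path functional, called the work. This is related to Yau's relative entropy method \cite{Yau}. For stochastic KdV, white noise of growing variance is transported exactly, which was used in \cite{OQS}. Here the comparison is not exact, and we only bound the work by $N^\eps$.
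\item \emph{Normal forms.} One integration by parts in time reduces the required space-time estimates, including that of the work, to polynomials of the solution at a single time. We bound these by the variational method of Barashkov and Gubinelli \cite{BG} and the tensor estimates of Deng, Nahmod, and Yue \cite{DNY}.
\item \emph{Stability.} If two solutions both satisfy these space-time estimates, their difference is determined by its low frequencies. As in Bourgain and Bulut \cite{BB}, we use a priori bounds for each solution separately. They replace the higher-order expansions of \cite{Bri,BDNY}.
\item \emph{Coupling.} A small change of the noise makes the low frequencies of $u_{2N}$ follow those of $u_N$. Such couplings come from ergodic theory \cite{EMS,Hai} and were applied to well-posedness in \cite{KS}. We can therefore read off an estimate at frequency $K$ from a truncation $N=K^C$. This turns the loss $N^\eps$ into a harmless loss $K^{C\eps}$.
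\end{enumerate}

\subsection{Overview}
Section \ref{sec:local} contains the stability theory and Section \ref{sec:global} the globalization argument. They prove Theorem \ref{thm} assuming Lemma \ref{lem:z} and Proposition \ref{prop:master}. Section \ref{sec:tools} collects tools, and Sections \ref{sec:objects} and \ref{sec:work} prove these two statements.

\subsection{Notation}
The torus carries normalized Lebesgue measure. The letters $J,K,L,\ell,N$ denote dyadic integers, and expressions such as $K^\delta$ are rounded to dyadic integers. We set $\Pi_0=\Pi_{1/2}=0$ and $P_K=\Pi_K-\Pi_{K/2}$. These projections have norm $\lesssim\log^3(2K)$ on every $L^p$. We use $\|f\|_{\cC^s}=\sup_KK^s\|P_Kf\|_\infty$. The free flow on pairs $x=(u,v)$ is $S(t)$, and
\[
\I F(t)=\int_0^t\om^{-1}\sin((t-s)\om)F(s)\,ds .
\]
Constants may depend on an upper bound for $T$. We write $X\lx Y$ if $X\le C_\eta N^\eta Y$ for every $\eta>0$. For random variables, this is meant in every $L^p$ with $p<\infty$.

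\section{Local theory}\label{sec:local}

\subsection{Function spaces}
We work on $[0,\tau]\subseteq[0,T]$. Let $\|w\|_\X$ be the infimum of $\sum_\pm\int\|w_\pm(\lambda)\|_{H^{1/2}}d\lambda$ over all representations $w(t)=\sum_\pm\int e^{it(\lambda\pm\om)}w_\pm(\lambda)\,d\lambda$ on $[0,\tau]$. For a function $F$ and a time-dependent operator $\sA$, put
\begin{align*}
\|F\|_\Y&=\sup\Big\|\jb{\lambda/\om}^{-1/2}\int_Ie^{-it(\lambda\pm\om)}F\,dt\Big\|_{H^{-1/2}},\\
\tn\sA&=\sup\Big\|\int_Ie^{-it(\lambda\pm\om)}\sA(t)e^{\pm'it\om}dt\Big\|_{H^{1/2}\to H^{-1/2}}.
\end{align*}
The suprema are over intervals $I\subseteq[0,\tau]$, real $\lambda$, and signs. The norm $\tn\sA$ is comparable to the best constant in $|\int_I\jb{\sA w,\phi}dt|\le C\|w\|_\X\|\phi\|_\X$. It is invariant under adjoints, and $\|\sA w\|_\Y\le\tn\sA\|w\|_\X$. Clearly
\[
\|P_\ell w\|_{L^\infty_tL^2_x}\lesssim\ell^{-1/2}\|w\|_\X,\qquad\|P_\ell F\|_\Y\lesssim\ell^{-1/2}\|F\|_{L^1_tL^2_x}.
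\]
Since $|\om_{n+q}-\om_n|\le|q|$, we also have $\|(\Pi_Jf)w\|_\X\lesssim J^C\|f\|_\X\|w\|_\X$.

\begin{lemma}[Energy estimate]\label{lem:energy}
We have $\|P_\ell\I F\|_\X\lesssim\log(2\ell)\|P_\ell F\|_\Y$. If $\Lambda\ge K$ and $(\partial_t^2+\om^2+\Lambda^2)w=\Pi_KF$ with zero data, then $\|w\|_\X\lesssim K^C\Lambda^{-1/3}\|\Pi_KF\|_\Y$.
\end{lemma}

\begin{proof}
Extend $F$ by zero and write its time frequency as $\sigma=\lambda\pm\om$, where $\pm\sigma\ge0$. We obtain a particular solution by replacing $e^{it\sigma}$ with $e^{it\sigma}/(\om^2-\sigma^2)$ if $|\lambda|\ge1$, and with $(e^{it\sigma}-e^{\pm it\om})/(\om^2-\sigma^2)$ otherwise. Its $\X$-norm on $[-1,T]$ is
\[
\lesssim\|P_\ell F\|_\Y\int\jb\lambda^{-1}\jb{\lambda/\ell}^{-1/2}d\lambda .
\]
It differs from $P_\ell\I F$ by a free wave. This free wave obeys the same bound, because $\I F=0$ on $[-1,0]$. The second estimate is proved in the same way, one mode at a time. The relevant integral is $\int\jb\sigma^{1/2}(\Lambda+|\sigma|)^{-1}\jb{|\sigma|-\Lambda}^{-1}d\sigma$.
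\end{proof}

\subsection{Regular paths}
For a function $u$, define
\[
V_K(u)=(\Pi_Ku)^2-\sigma_K,\qquad\sA^Kw=3V_K(u)\Pi_Kw,\qquad
\sX^K_Jw=6\,\Pi_Ku\cdot\Pi_J(\Pi_Ku\cdot\Pi_Kw).
\]
The operator $\sA^K$ is the linearized Wick cube. Its part $\sX^K_J$ does not benefit from dispersion. We denote the dyadic increments by
\[
\Delta_K=b_K-b_{K/2},\qquad\sA_K=\sA^K-\sA^{K/2},\qquad\sX_{K,J}=\sX^K_J-\sX^{K/2}_J.
\]
Let $\kappa>0$ be small.

\begin{definition}\label{def:regular}
Let $D\ge1$ and $N\le\infty$. A function $u$ is $(D,N)$-regular on $[0,\tau]$ if the following hold for all $K\le N$ and all $J,L,\ell$, with $B=DK^\kappa$:
\begin{gather}
\|P_Ku\|_{L^\infty_{t,x}}\le BK^{1/2},\qquad\|\Pi_J(V_K-V_{K/2})(u)\|_{L^\infty_{t,x}}\le BJ^{3/2}K^{-1/2},\tag{R1}\label{R1}\\
\|P_\ell\Delta_K(u)\|_\Y\le B\ell K^{-1/2},\qquad\|P_\ell\I\Delta_K(u)\|_{L^\infty_{t,x}}\le B(\ell/K)^{1/2},\tag{R2}\label{R2}\\
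\tn{P_\ell(\sA_K-\sX_{K,J})P_L}\le BJ^{-1}\big(\max(\ell,L)/K\big)^{1/2}\quad\text{if }J^2\le\min(\ell,L).\tag{R3}\label{R3}
\end{gather}
It is regular if it is $(D,\infty)$-regular for some $D$.
\end{definition}

The left-hand sides of \eqref{R2} and \eqref{R3} vanish unless $\ell,L\lesssim K$. The operator $P_\ell\sX_{K,1}P_L$ vanishes unless $K\sim\max(\ell,L)$, and \eqref{R1} bounds it at each time. Hence
\begin{equation}\label{eq:A}
\tn{P_\ell\sA_KP_L}\lesssim B^2\big(\max(\ell,L)/K\big)^{1/2}.
\end{equation}
If $J^2\le\ell\le K$, then
\begin{equation}\label{eq:TT}
\|P_\ell(\Pi_Ku\cdot P_Jf)\|_\Y\lesssim BJ^{-1/2}\|f\|_{L^2_{t,x}}.
\end{equation}
For $J=1$ this follows from \eqref{R1}. For $J\ge2$, the $TT^*$-argument reduces it to a bound on $P_\ell(\sX^K_J-\sX^K_{J/2})P_\ell$, which follows from \eqref{R3}.

We also need two properties of $z$. Put $Z_1^K=V_K(z)$ and $Z_2^K=\Pi_Kz$. For $J\le K^{1/10}$, $K^{3/4}\le\ell_0\le K/2$, and $K\le K^+\le K^2$, define
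\[
\cK_{ij}=\Pi_J\big(Z_i^K\Pi_K-Z_i^{K/2}\Pi_{K/2}\big)\,\I\,(\Pi_K-\Pi_{\ell_0})\,Z_j^{K^+}\Pi_J .
\]
These operators describe a low-frequency perturbation that travels to frequency $K$ and returns.

\begin{lemma}\label{lem:z}
There is a random $D$ with finite moments of all orders such that, on $[0,T]$,
\begin{gather}
\tn{P_\ell(\Pi_Kz)P_L}\le D(K\ell L)^\kappa\min(\ell,L)^{-1},\tag{Z1}\label{Z1}\\
\|\cK_{ij}f\|_{L^2_{t,x}}\le DK^\kappa J^CK^{-1/6}\|f\|_{L^2_{t,x}}\qquad\text{if }(i,j)\ne(1,1),\tag{Z2}\label{Z2}\\
\|9\cK_{11}f-t^2(\gamma_K-\gamma_{K/2})\Pi_Jf\|_\Y\le DK^\kappa\big(J^CK^{-1/6}+\ell_0/K\big)\|f\|_{L^2_{t,x}}.\tag{Z3}\label{Z3}
\end{gather}
\end{lemma}

\subsection{Stability theory}

\begin{proposition}[Stability]\label{prop:stab}
There are $\kappa_0,c,C>0$ such that the following holds for $\kappa\le\kappa_0$. Let $N\le N_1,N_2\le\infty$ with $N$ finite. Let $u$ be $(D,N_1)$-regular and $u'$ be $(D,N_2)$-regular on $[0,\tau]$, and let $z$ satisfy \eqref{Z1}--\eqref{Z3}. Let $(CD)^C\le K_0\le N$ and $w=u-u'$. Assume that
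\begin{align*}
P_\ell u&=P_\ell(z-\I b_{N_1}(u))&&\text{for }\ell\le N,\\
P_\ell u'&=P_\ell(z-\I b_{N_2}(u'))&&\text{for }K_0<\ell\le N.
\end{align*}
Assume also that either the second identity holds for $\ell\le K_0$ as well, or $\|\Pi_{K_0}w\|_\X\le K_0^{-1}$. Then
\[
\|\Pi_{K_0}(b_{N_1}(u)-b_{N_2}(u'))\|_\Y\le K_0^C\big(\|\Pi_{K_0}w\|_\X+N^{-c}\big).
\]
\end{proposition}

\begin{proof}
Choose $1\gg\delta_2\gg\delta_1\gg\delta$, then $\theta\ll\delta^2$, and then $\kappa_0\ll\delta\theta$. We write $X\preceq Y$ if $X\lesssim D^CL^{C\kappa_0}Y$, where $L$ is the frequency under consideration. Put $e(\ell)=\|P_\ell w\|_\X$ and $F=b_{N_1}(u)-b_{N_2}(u')$. A bar denotes the average of the objects built from $u$ and from $u'$. Then
\begin{equation}\label{eq:diff}
b_K(u)-b_K(u')=\bar\sA^Kw+t^2\gamma_K\Pi_Kw-\tfrac12(\Pi_Kw)^3 .
\end{equation}
By \eqref{R2} and Lemma \ref{lem:energy}, each of $r=u-z$, $r'=u'-z$, and $w$ satisfies
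\begin{equation}\label{eq:r}
\|P_\ell r\|_{L^\infty_{t,x}}+\ell^{-1/2}\|P_\ell r\|_\X\preceq1\qquad(\ell\le N).
\end{equation}

\emph{Step 1: The difference gains half a derivative.} We show that
\begin{equation}\label{eq:gain}
e(\ell)\preceq1\qquad(\ell\le N^{1/3}).
\end{equation}
We may assume that $P_\ell w=-P_\ell\I F$, since otherwise $e(\ell)\le1$. Let $\ell\le K\le\min(\ell^2,N)$ and $0<a\le1/2$, and suppose that $e(L)\preceq L^a$ for $L\le K$.

By \eqref{R2}, replacing $F$ with \eqref{eq:diff} costs $\preceq\ell K^{-1/2}$. The last two terms of \eqref{eq:diff} contribute $\preceq1$ by \eqref{eq:r}. On $P_Lw$ we use \eqref{R3} with the largest admissible $J$, which contributes $\preceq\ell^{-1/2}K^a+1$. It remains to estimate the $\sX$-terms. Omitting $\Pi_K$ and putting $w_J=\sum_{J^2\le L\le K}P_Lw$, they equal
\[
3\sum_{J^2\le\ell}P_\ell\big[u\,f_J-w\,P_J(u'w_J)\big],\qquad f_J=P_J((u+u')w_J).
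\]
With $K'=\min(K,4J^2)$, we have
\[
f_J=P_J\big[(V_K-V_{K'})(u)-(V_K-V_{K'})(u')\big]+P_J\big(\Pi_{K'}(u+u')\cdot\Pi_{K'}w_J\big).
\]
Thus \eqref{R1} gives $\|f_J\|_{L^\infty_tL^2_x}\preceq J^{1/2}+J^{2a}$. By \eqref{eq:TT}, the terms $uf_J$ contribute $\preceq1+\ell^{a-1/4}$. The function $2P_J(u'w_J)=f_J-P_J(ww_J)$ has $L^2_x$-norm $\preceq\ell^{1/2}$, so the other terms contribute $\preceq1$. Altogether,
\[
e(\ell)\preceq\ell K^{-1/2}+\ell^{-1/2}K^a+\ell^{a-1/4}+1 .
\]
By \eqref{eq:r}, we can take $a=1/2$ and $K=\ell^{3/2}$. This gives $e(\ell)\preceq\ell^{1/4}$ for $\ell\le N^{2/3}$. Taking $a=1/4$ and $K=\ell^2$ then gives \eqref{eq:gain}.

\emph{Step 2: High frequencies.} Put
\[
F_K=\Delta_K(u)-\Delta_K(u'),\qquad\rho_K=(V_K-V_{K/2})(u)-(V_K-V_{K/2})(u'),
\]
and
\[
\fe=\sup_{\ell\le N^{1/3}}\ell^{-\theta}e(\ell),\qquad
\fd=\sup_{K\le N}K^\delta\big(\|\Pi_{K^\delta}F_K\|_\Y+\|\Pi_{K^\delta}\rho_K\|_{L^2_{t,x}}\big).
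\]
Let $\eta$ denote any quantity bounded by $K_0^C(\|\Pi_{K_0}w\|_\X+N^{-c})$. In both suprema, the frequencies $\le K_0$ contribute $\eta$. The frequencies $>N^{\delta/3}$ also contribute $\eta$, by \eqref{eq:gain}, \eqref{R1}, and \eqref{R2}.

Let $J^2\le\ell$ and $\ell^{1/\delta}\le K_*\le\min(\ell^{2/\delta},N^{1/3})$. Put $w^\sharp=(\Pi_{K_*}-\Pi_{J^2})w$. Then
\begin{equation}\label{eq:dec}
\begin{gathered}
P_\ell F=P_\ell\bar\sA^{K_*}\Pi_{J^2}w+P_\ell\bar\sX_J^{K_*}w^\sharp+\mathrm{Err},\\
\|\mathrm{Err}\|_\Y\preceq J^{-1}K_*^\theta(\fe+\fd)+\ell N^{-1/3}.
\end{gathered}
\end{equation}
To see this, use \eqref{eq:diff}, \eqref{eq:r}, and \eqref{R3} for the increments with $K\le K_*$. Use the definition of $\fd$ for $K_*<K\le N$, and \eqref{R2} for $K>N$.

Now let $K_0<\ell\le N^{\delta/3}$, $K_*=\ell^{1/\delta}$, and $J=\ell^{\delta/4}$. By \eqref{eq:A}, the first term in \eqref{eq:dec} is $\preceq J^{2\theta}\fe$. As in Step 1, the second term is
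\[
3P_\ell[uf-w\Pi_J(u'w^\sharp)],\qquad f=\Pi_J((u+u')w^\sharp).
\]
The two factors in $\Pi_J(u'w^\sharp)$ have comparable frequencies. Hence the term containing them is $\preceq\ell^{-1/2}K_*^\theta\fe$. With $K'=\ell^{1/4}$,
\[
f=\Pi_J\big(\Pi_{K'}(u+u')\cdot\Pi_{K'}w^\sharp\big)+\sum_{K'<K\le K_*}\Pi_J\rho_K,
\]
so $\|f\|_{L^2_{t,x}}\preceq\ell^{\theta/4}\fe+\fd$. Since $\|P_\ell(uf)\|_\Y\preceq\|f\|_{L^2_{t,x}}$, we obtain
\begin{equation}\label{eq:e}
\fe\lesssim D^CK_0^{-\theta/2}(\fe+\fd)+\eta .
\end{equation}

\emph{Step 3: The return to low frequencies.} Fix $K_0<K\le N^{\delta/3}$. Put
\[
J_i=K^{\delta_i},\qquad K^+=KJ_1^2,\qquad\ell_0=\max(K_0,K/J_1^2),\qquad P=\Pi_K-\Pi_{\ell_0}.
\]
We write $\approx$ for equality up to errors of norm $\preceq K^{-2\delta}(\fe+\fd)+K^{-\delta}\eta$. The norm is that of $\X$ for $w$, of $\Y$ for $F_K$, and of $L^2_{t,x}$ for $\rho_K$. If $\ell_0=K_0$, then $K\le K_0^2$, and any term bounded by $K^C\|\Pi_{K_0}w\|_\X$ is such an error.

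We first replace $u$ and $u'$ by $z$. Let $g=\Pi_{J_2}\bar r$. For $K/2\le K'\le K^+$,
\begin{equation}\label{eq:replace}
\tn{P\big(\bar V_{K'}-Z_1^{K'}-2gZ_2^{K'}\big)\Pi_{J_1^2}}\preceq J_1^CJ_2^{-1/2}.
\end{equation}
Indeed, the function in parentheses is
\[
2Z_2^{K'}\sum_{J_2<L\le K'}P_L\bar r+\overline{(\Pi_{K'}r)^2}.
\]
The last term contributes $\preceq\ell_0^{-1/2}$. In the sum, we combine $P_L\bar r$ with the low-frequency input and use \eqref{eq:r} and \eqref{Z1}. This gives $J_1^CL^{1/2}/\min(\ell_0,L)$, which proves \eqref{eq:replace}.

Next we apply \eqref{eq:dec} with $J=J_1$ and $K_*=K^{1/\delta}$ to all $\ell_0<\ell\le K$. In the first term, \eqref{eq:A} allows us to replace $K_*$ by $K^+$, and we then use \eqref{eq:replace}. In the second term, \eqref{eq:r} allows us to replace the outer factors $u,u'$ by $z$. Thus
\begin{equation}\label{eq:up}
Pw\approx-\I P\big(3Z_1^{K^+}f_1+Z_2^{K^+}f_2\big),
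\end{equation}
where
\[
f_1=\Pi_{J_1^2}w,\qquad f_2=6gf_1+3\Pi_{J_1}\big(\Pi_{K_*}(u+u')\,w^\sharp\big).
\]
The function $f_2$ has frequency at most $2J_2$, and $\|f_2\|_{L^2_{t,x}}\preceq J_2^C\fe$.

The increment of the cubic term in \eqref{eq:diff} contains a factor $P_Kw$, so it is $\preceq K^{-1/2+\theta}\fe$. By \eqref{eq:A} and \eqref{eq:r},
\begin{align*}
\Pi_{K^\delta}F_K&\approx\Pi_{K^\delta}\big[\bar\sA_KPw+t^2(\gamma_K-\gamma_{K/2})f_1\big],\\
\Pi_{K^\delta}\rho_K&\approx2\Pi_{K^\delta}\big(Z_2^K\Pi_K-Z_2^{K/2}\Pi_{K/2}\big)Pw .
\end{align*}
The operators acting on $Pw$ have norm $\preceq1$, so we may insert \eqref{eq:up}. We then use the adjoint of \eqref{eq:replace}. With $J=2J_2$ in the definition of $\cK_{ij}$, this gives
\begin{align*}
\Pi_{K^\delta}F_K&\approx-\Pi_{K^\delta}\big[9\cK_{11}f_1-t^2(\gamma_K-\gamma_{K/2})f_1+3\cK_{12}f_2+6g(3\cK_{21}f_1+\cK_{22}f_2)\big],\\
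\Pi_{K^\delta}\rho_K&\approx-2\Pi_{K^\delta}\big[3\cK_{21}f_1+\cK_{22}f_2\big].
\end{align*}
By \eqref{Z2} and \eqref{Z3}, both right-hand sides are $\approx0$. Here either $\ell_0/K=J_1^{-2}$, or $\ell_0=K_0$ and $f_1$ is controlled by $\Pi_{K_0}w$. We conclude that
\[
\fd\lesssim D^CK_0^{-\delta/2}(\fe+\fd)+\eta .
\]

Together with \eqref{eq:e} and $K_0\ge(CD)^C$, this gives $\fe+\fd\lesssim\eta$. If $K_0^{1/\delta}>N^{1/3}$, the proposition follows directly from \eqref{R2}. Otherwise, we bound $\Pi_{K_0}F_K$ by $K_0^C\fe$ for $K\le K_0^{1/\delta}$ and by $K^{-\delta}\fd$ for $K_0^{1/\delta}<K\le N$. For the increments with $K>N$ we use \eqref{R2}.
\end{proof}

\section{Global theory}\label{sec:global}

Fix $0<t_0\le T$ and a small $\eps>0$. The process $x_t=(u_N,\partial_tu_N)(t)$ is a finite-dimensional diffusion with generator
\[
\cL=v\cdot\nabla_u-(\om^2u+b)\cdot\nabla_v+\Delta_v,\qquad b=\Pi_Nb_N(u).
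\]

\subsection{Reference measures and the work}
Let $M=0$, or let $M\le N$ be dyadic. We use $M>0$ only for $t\ge t_0$. Define a centered Gaussian measure $\fg_t^M$, with density $g_t$, mode by mode:
\begin{itemize}
\item For $|n|_\infty>M$, and for all $n$ if $M=0$, it is the law of $(z,\partial_tz)(t)$.
\item On the range of $\Pi_M$, the variables $\om u$ and $v-u/(2t)$ are independent white noises of variance $t$.
\end{itemize}
The parameter $M$ removes the oscillating part of the covariance of $z$ at low frequencies. Put
\[
R_t(u)=\frac1t\int_{\T^3}\Big(\frac14\big(u^4-6\sigma_Nu^2+3\sigma_N^2\big)+\frac12t^2\gamma_Nu^2\Big),
\]
so that $\nabla_uR_t=b/t$. Let $R_4$ be the component of $R_t$ in the fourth Wiener chaos of $\fg_t^M$. The reference measure is
\[
\nu_t^M=e^{-R_t-a(t)}\fg_t^M,\qquad a(t)=\tfrac12\E_{\fg}R_4^2-\E_{\fg}R_t .
\]
It is not normalized. If $\rho_t$ is its density, we define the work by
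\[
Q=\rho^{-1}(\cL^*-\partial_t)\rho,\qquad\W_N^M(s,t)=\int_s^tQ_{t'}(x_{t'})\,dt'.
\]
For $M=0$, the density $g_t$ solves the linear Fokker--Planck equation. Therefore
\begin{equation}\label{eq:Q0}
Q=\partial_t(R_t+a)+\jb{b,\zeta},\qquad\zeta=v/t+\nabla_v\log g_t .
\end{equation}
The covariance formula \eqref{eq:cov} below gives $|\zeta|\lesssim N^C(t^{-2}|u|+t^{-1}|v|)$. For $K\le N$, the functional $\W_K^0$ is evaluated on the path $\Pi_Kx$.

\begin{lemma}[Jarzynski inequality]\label{lem:jar}
Let $0<s<t$. Let $\Omega$ be an event determined by time $s$ such that $\P(\Omega,x_s\in\cdot)\le e^A\nu_s^M$. Then
\[
\E\big[1_\Omega e^{-\W_N^M(s,t)};\,x_t\in\cdot\big]\le e^A\nu_t^M .
\]
Moreover, $\E[e^{-\W_N^0(0,t)};\,x_t\in\cdot]\le\nu_t^0$.
\end{lemma}

\begin{proof}
The drift is divergence-free and the noise is additive. For each noise path, the flow $\Phi$ from time $s$ to time $t$ is therefore a volume-preserving diffeomorphism. Its inverse is the flow of a diffusion $y_r$ with generator $\cL^*_{t-r}$. By the definition of $Q$, the process
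\[
\rho_{t-r}(y_r)\exp\Big(-\int_0^rQ_{t-r'}(y_{r'})\,dr'\Big)
\]
is a nonnegative local martingale, and hence a supermartingale. The change of variables $y=\Phi(x)$ gives
\[
\E\int f(\Phi(x))e^{-\W}\rho_s(x)\,dx\le\int f(y)\rho_t(y)\,dy\qquad(f\ge0).
\]
The first claim follows from the Markov property.

For the second claim, let $s\to0$ with $N$ fixed. The law of $x_s$ and the measure $\nu_s^0$ both approach $\fg_s^0$ in total variation. For the former this is Girsanov's theorem. For the latter, $R_s+a(s)$ is bounded below and tends to zero in probability. Since $u_N(t)=O(t^{4/3})$ and $\partial_tu_N(t)=O(t^{1/3})$, formula \eqref{eq:Q0} shows that $\W_N^0(0,s)\to0$. Truncating the exponential and passing to the limit proves the claim.
\end{proof}

\subsection{Master estimate}
A stopping time $\tau\le T$ is \emph{$A$-controlled} if, for every $t>0$,
\[
\P(t<\tau,\ x_t\in\cdot)\le e^A\nu_t^{M}
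\]
for some $M=M(t)\le A$, with $M(t)=0$ for $t<t_0$.

\begin{proposition}[Master estimate]\label{prop:master}
Let $N$ be large and $N^\eps\le A\le N^{2\eps}$, and let $\tau$ be $A$-controlled.
\begin{enumerate}[(i)]
\item Outside an event of probability $N^{-1}$, $u_N$ is $(A^4,N)$-regular on $[0,\tau]$, even with $\kappa=0$.
\item Let $A^{C_0}\le K\le N$, where $C_0$ is an absolute constant. Outside an event of probability $N^{-1}$,
\[
\sup_{t\le\tau}|\W_N^0(0,t)-\W_K^0(0,t)|\le A^{9/10}.
\]
\item If $M\sim A$, $t_0\le s\le t\le T$, and $p<\infty$, then
\[
\Big\|\sup_{s\le t'\le t\wedge\tau}|\W_N^M(s,t')|\Big\|_{L^p}\lesssim_p(t-s)A\sqrt{\log N}+A^{2/3}.
\]
\item If $t\ge t_0$ and $E\ge\max(N^\eps,M,M')$, then
\[
\nu_t^M\big(d\nu_t^M/d\nu_t^{M'}>e^{CE}\big)\le e^{-2E}.
\]
\end{enumerate}
The constants and the threshold for $N$ may depend on $t_0$. For $T=t_0\le1$, those in (i) and (ii) do not.
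\end{proposition}

The bound in (ii) is sublinear in $A$, which permits an induction on $N$. The bound in (iii) is almost linear in $A$, which permits an iteration in time.

\subsection{Bounds for a fixed truncation}
Define the event
\[
\cG_N=\Big\{\sup_{t\le t_0}\W_N^0(0,t)<N^\eps\Big\}.
\]

\begin{proposition}\label{prop:fixed}
For large $N$, there is an $N^{2\eps}$-controlled stopping time $\tau_N$, which is a function of the path of $u_N$, with the following properties. The time $\tau_N\wedge t_0$ is the first time at which $\W_N^0(0,t)=N^\eps$, capped at $t_0$, and
\[
\P(\cG_N,\ \tau_N<T)\le(\log N)^{-10}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:jar}, the stated stopping time is $N^\eps$-controlled up to $t_0$. Divide $[t_0,T]$ into $O((\log N)^{3/4})$ intervals $[t_j,t_{j+1}]$ of length at most $(\log N)^{-3/4}$. Suppose that, on the event that we have not stopped, the law at time $t_j$ is at most $e^{A_j}\nu_{t_j}^M$. Here $A_j\ge N^\eps$ is dyadic and $M\le A_j$.

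We stop at $t_j$ if $d\nu^M/d\nu^{A_j}>e^{CA_j}$ at the point $x_{t_j}$. By Proposition \ref{prop:master}(iv), this has probability at most $e^{-A_j}$. Otherwise we continue, and stop if $\W_N^{A_j}(t_j,t)$ reaches $A_j$. By Lemma \ref{lem:jar}, the law before stopping is at most $e^{(C+1)A_j}\nu_t^{A_j}$ on $[t_j,t_{j+1}]$. We can therefore take $A_{j+1}\sim A_j$.

By Proposition \ref{prop:master}(iii), the probability of stopping in this interval is $\lesssim_p(\log N)^{-p/4}$ for every $p$. Finally,
\[
A_j\le N^\eps\exp\big(C(\log N)^{3/4}\big)\le N^{2\eps}
\]
throughout the construction.
\end{proof}

\subsection{Coupling two truncations}
Fix $\eps'>0$ small, and assume that $\eps\ll\kappa\eps'$.

\begin{proposition}[Coupling]\label{prop:couple}
For large $N$, there is a coupling $(u,u')$ of the laws of $u_N$ and $u_{2N}$ with the following property, outside an event of probability $(\log N)^{-2}$. If $u\in\cG_N$, then $u'\in\cG_{2N}$, the path $u$ is $(N^{9\eps},N)$-regular on $[0,T]$ with $\kappa=0$, and
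\[
\|\Pi_{N^{\eps'}}(u-u')\|_{C^1([0,T];L^2)}\le N^{-c/2}.
\]
For $T=t_0\le1$, the threshold for $N$ does not depend on $t_0$.
\end{proposition}

\begin{proof}
Let $K_0=N^{\eps'}$, and let $\Lambda$ be a large fixed power of $K_0$. Put $u=u_N$. Let $u'$ solve the equation with truncation $2N$, the same noise, and the additional force
\[
f=\Lambda^2\Pi_{K_0}(u-u').
\]
We switch this force off when $\int_0^t\|f\|_2^2$ reaches $N^{-c}$. By Girsanov's theorem and Pinsker's inequality, the laws of $u'$ and $u_{2N}$ differ by $O(N^{-c/2})$ in total variation. Hence Propositions \ref{prop:master} and \ref{prop:fixed} apply to both paths, up to this error. We discard their exceptional events. We also discard the event that Lemma \ref{lem:z} fails with $D=N^{9\eps}$ or that $\|\Pi_{K_0}z\|_{C^1_tL^2_x}>K_0^2$.

Let $\tau$ be the minimum of $\tau_N(u)$, $\tau_{2N}(u')$, and the switching time. On $[0,\tau]$, the difference $w=u-u'$ solves
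\[
(\partial_t^2+\om^2+\Lambda^2)\Pi_{K_0}w=-\Pi_{K_0}\big(b_N(u)-b_{2N}(u')\big).
\]
Lemma \ref{lem:energy} and \eqref{R2} give $\|\Pi_{K_0}w\|_\X\le K_0^{-1}$. Proposition \ref{prop:stab} then gives
\[
\|\Pi_{K_0}w\|_\X\lesssim K_0^C\Lambda^{-1/3}\big(\|\Pi_{K_0}w\|_\X+N^{-c}\big),
\]
and so $\|\Pi_{K_0}w\|_\X\le N^{-c}$. For small $\eps'$, the force is therefore never switched off. The equation also gives the asserted $C^1$-bound on $[0,\tau]$.

We now compare the work. By \eqref{R2}, both paths satisfy $|\Pi_{K_0}v|\le K_0^C$, and hence $|\Pi_{K_0}u|\le tK_0^C$. On this convex set, the polynomial \eqref{eq:Q0} with truncation $K_0$ has gradient $O(K_0^C)$, uniformly in $t$. The values of $\W_{K_0}^0$ on the two paths thus differ by $o(1)$. Proposition \ref{prop:master}(ii), applied to the stopping times capped at $t_0$, gives
\[
\big|\W_{2N}^0(0,t)[u']-\W_N^0(0,t)[u]\big|\le3(2N)^{9\eps/10}\qquad(t\le\tau\wedge t_0).
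\]
The right-hand side is less than $(2N)^\eps-N^\eps$. Thus $u\in\cG_N$ implies $u'\in\cG_{2N}$, and then $\tau=T$ by Proposition \ref{prop:fixed}. Finally, we modify $u'$ on an event of probability $O(N^{-c/2})$ so that it has exactly the law of $u_{2N}$.
\end{proof}

\subsection{Global well-posedness}

\begin{proof}[Proof of Theorem \ref{thm}]
Fix $\eta>0$, $T\ge1$, and $\kappa\le\kappa_0$.

\emph{Step 1: Choice of $t_0$.} Choose $N_1$ above the threshold of Proposition \ref{prop:couple} for $T=t_0\le1$, and so large that $\sum_{N\ge N_1}(\log N)^{-2}\le\eta$. The sum is over dyadic $N$. The work is continuous in time, so we can choose $t_0$ with $\P(\cG_{N_1})\ge1-\eta$. Proposition \ref{prop:couple} on $[0,t_0]$ then gives
\[
\P(\cG_N)\ge1-2\eta\qquad\text{for all }N\ge N_1.
\]

\emph{Step 2: Uniform regularity.} Choose $N_2\ge N_1$ above the threshold for $t_0$ and $T$. By gluing the couplings, we realize copies $\tilde u_N$ of all $u_N$, $N\ge N_2$, on one probability space. With probability at least $1-3\eta$, the conclusion of Proposition \ref{prop:couple} holds for all consecutive pairs. We restrict to this event.

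Given $K$, put $N_K=\max(N_2,K^{2/\eps'})$. For $N_2\le N\le N_K$, conditions \eqref{R1}--\eqref{R3} at scale $K$ hold for $\tilde u_N$ with
\[
B=N_K^{9\eps}\le N_2K^\kappa.
\]
For $N>N_K$, we have
\[
\|\Pi_K(\tilde u_N-\tilde u_{N_K})\|_{L^\infty_tL^2_x}\lesssim N_K^{-c/2}.
\]
The quantities in \eqref{R1}--\eqref{R3} at scale $K$ depend only on $\Pi_Ku$, with Lipschitz constant $O(K^CN_K^{C\eps})$. Hence they hold for $\tilde u_N$ with $B$ doubled.

We have shown that there is a $D$, independent of $N$, such that
\begin{equation}\label{eq:uniform}
\P\big(u_N\text{ is }(D,N)\text{-regular on }[0,T]\big)\ge1-3\eta\qquad(N\ge N_2).
\end{equation}

\emph{Step 3: Convergence.} We return to the original noise and enlarge $D$ so that Lemma \ref{lem:z} holds with probability $1-\eta$. Let $N'\ge N$ and $w=u_N-u_{N'}$. With probability $1-7\eta$, Proposition \ref{prop:stab} applies on every $[0,t]\subseteq[0,T]$, for any fixed $K_0\ge(CD)^C$. Since $w(0)=0$, the $\X$-norm of $\Pi_{K_0}w$ is controlled by the $L^2$-norm of its time derivative. Hence
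\[
\|\partial_t\Pi_{K_0}w(t)\|_2\le K_0^C\big(\|\partial_t\Pi_{K_0}w\|_{L^2([0,t];L^2)}+N^{-c}\big).
\]
By Gronwall's inequality, $\|\Pi_{K_0}w\|_{C^1_tL^2_x}\lesssim_{K_0}N^{-c}$. Moreover, \eqref{R2} shows that $r=u_N-\Pi_Nz$ satisfies
\[
\|P_\ell r\|_{L^\infty_{t,x}}+\ell^{-1}\|P_\ell\partial_tr\|_{L^\infty_tL^2_x}\lesssim D\ell^\kappa .
\]
Since $\kappa$ and $\eta$ are arbitrarily small and $K_0$ is arbitrarily large, (i) follows.

Conditions \eqref{R1}--\eqref{R3} are closed. By \eqref{eq:uniform}, the limit $u$ is almost surely regular. By \eqref{R2}, the series $\sum_K\Delta_K(u)$ converges, and the tails of $\sum_K\Delta_K(u_N)$ are small uniformly in $N$. We can thus pass to the limit in \eqref{eq:N}, which gives (ii). Finally, apply the Gronwall argument to two regular solutions, with $N_1=N_2=\infty$ in Proposition \ref{prop:stab}. Letting $N\to\infty$ gives (iii).
\end{proof}

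\section{Ingredients and tools}\label{sec:tools}

\subsection{Counting estimates}
In a sum over frequencies, $\Omega$ denotes $\sum_j\pm_j\om_{n_j}$ for a fixed choice of signs. The symbol $\sum^L$ means that the largest frequency is $\sim L$. The two-ball counting lemma \cite[Lemma 4.17]{Bri} states that
\[
\#\{n:\jb n\sim L_1,\ \jb{q-n}\sim L_2,\ |\om_n\pm\om_{q-n}-\mu|\le1\}\lesssim\frac{\min(L_1,L_2)^3}{\min(\jb q,L_1,L_2)}.
\]
This and a volume bound give, uniformly in $\mu$,
\begin{equation}\label{C1}
\sum_{n_1+n_2=q}^L\om_{n_1}^{-2}\om_{n_2}^{-2}\lesssim\frac1L,\qquad
\sum_{n_1+n_2=q}^L\om_{n_1}^{-2}\om_{n_2}^{-2}1_{|\Omega-\mu|\le1}\lesssim\frac1{L\jb q}.
\end{equation}
Both sums vanish unless $L\gtrsim\jb q$. Summing first over a pair that contains the largest frequency, we obtain
\begin{equation}\label{C2}
\sum_{n_1+n_2+n_3=k}^L\prod_j\om_{n_j}^{-2}1_{|\Omega-\mu|\le1}\lx\frac1L,\qquad
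\sum_{n_1+\dots+n_4=0}^L\prod_j\om_{n_j}^{-2}1_{|\Omega-\mu|\le1}\lesssim1 .
\end{equation}
All frequencies are $O(N)$. Replacing the indicator by $\Xi=\jb{\Omega-\mu}^{-1}$ therefore costs only a logarithm.

\subsection{Cancellations}
For $s\ge t$, the covariance of $\hat z(s,n)$ and $\hat z(t,n)$ is
\[
C_n(s,t)=C_n'+C_n'',\qquad C_n'=\frac{t\cos((s-t)\om_n)}{\om_n^2},\qquad C_n''=-\frac{\sin(t\om_n)\cos(s\om_n)}{\om_n^3}.
\]
Part (a) below is a version of the sine cancellation of \cite{GKO24}. The symmetrization in part (b) follows \cite{BDNY}.

\begin{lemma}\label{lem:loops}
Let $I\subseteq[0,T]$ be an interval, let $I_t=I\cap[t,T]$, and let $\mu\in\mathbb R$.
\begin{enumerate}[(a)]
\item Let $c(m,m')$ be bounded, symmetric, and supported where $\max(\om_m,\om_{m'})\gtrsim L$. Put
\[
\mathcal B(s,t)=\sum_{m+m'=q}c(m,m')\frac{\sin((s-t)\om_m)}{\om_m}C_{m'}(s,t).
\]
Then $|\int_{I_t}e^{i\mu s}\mathcal B\,ds|\lx\max(L,\jb q)^{-1}$. The operator with kernel $1_{s>t}\mathcal B$ obeys the same bound on $L^2([0,T])$. Both statements also hold with $C'$ in place of $C$.
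\item Put
\[
\mathcal S_k(s,t)=18\sum_{m+n_1+n_2=k}\frac{\sin((s-t)\om_m)}{\om_m}C_{n_1}(s,t)C_{n_2}(s,t),
\]
where the largest of $|m|_\infty,|n_1|_\infty,|n_2|_\infty$ lies in $(K/2,K]$. There is a function $\Gamma$ with $\|\Gamma\|_{L^2([-T,T])}\lx K^{-1/2}$ such that
\[
\Big|\int_{I_t}e^{i\mu s}\mathcal S_k\,ds-1_I(t)e^{i\mu t}t^2(\gamma_K-\gamma_{K/2})\Big|\lx\min\Big(1,\frac{|\mu|+\jb k}K\Big)+\sum_{e\in\partial I}|\Gamma(e-t)|.
\]
The terms with $|m|_\infty\le\ell_0\le K/2$ contribute $\lx\ell_0/K$ to the integral.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Restrict to a single scale $L\gtrsim\jb q$. The contribution of $C''$ is pointwise $\lesssim\sum\om_m^{-1}\om_{m'}^{-3}\lx1/L$. After symmetrization, the contribution of $C'$ is
\[
\frac t4\sum_\pm\sum_{m+m'=q}c(m,m')\,\frac{\om_m\pm\om_{m'}}{\om_m^2\om_{m'}^2}\,\sin\big((s-t)(\om_m\pm\om_{m'})\big).
\]
Integration in $s$ produces a factor $\Xi$. If the sign is negative or $\jb q\sim L$, the numerator is $O(\jb q)$ and we use \eqref{C1}. Otherwise $\om_m+\om_{q-m}$ has radial derivative $\gtrsim1$. Each unit interval of its values then contains $O(L^2)$ frequencies, and we again obtain $1/L$. The operator bound follows from Plancherel's theorem.

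(b) The integral is $\lx1$ by \eqref{C2}, so we may assume $|k|\ll K$. In a term containing $C''_{n_1}$, apply (a) to the sum over $m$ and $n_2$. Since $\sum\om_{n_1}^{-3}\lx1$, such terms contribute $\lx1/K$. The same holds for $C''_{n_2}$. By symmetry, the remaining term is $-t^2\partial_s\Gamma(s-t)$, where
\[
\Gamma(\tau)=6\sum_{n_1+n_2+n_3=k}\prod_j\om_{n_j}^{-2}\cos(\tau\om_{n_j})
\]
with the same restriction on the largest frequency. The time frequencies of $\Gamma$ are $O(K)$. By \eqref{C2}, each unit interval of them has total weight $\lx1/K$. This gives the $L^2$-bound and $|\int_{I_t}e^{i\mu s}\Gamma(s-t)ds|\lx1/K$.

After integrating by parts, it remains to prove that
\[
|\Gamma(0)-(\gamma_K-\gamma_{K/2})|\lesssim|k|/K .
\]
Now $\Gamma(0)$ is a sum of three convolutions $f_1*f_2*f_3(k)$. Here $f_1=\om^{-2}1_{K/2<|n|_\infty\le K}$ and $0\le f_2,f_3\le\om^{-2}$. The function $f_1(\cdot+k)-f_1$ has $\ell^1$-norm $O(|k|)$, and $f_2*f_3\lesssim1/K$ on its support. This proves the estimate.

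Finally, by \eqref{C1}, the terms with $|m|_\infty\le\ell_0$ contribute
\[
\lx K^{-1}\sum_{|m|_\infty\le\ell_0}\om_m^{-1}\jb{k-m}^{-1}\lesssim\ell_0/K.\qedhere
\]
\end{proof}

\subsection{Tensor estimates}
Fix $t$ and $M$. Choose two linear coordinates per frequency in which $\fg_t^M$ is the standard Gaussian measure. We write $|h|$ for the Euclidean norm in these coordinates. The functions $\hat u(n)$ and $\hat v(n)/\om_n$ have coefficients $O(\sqrt t/\om_n)$. In particular, $\|h\|_{H^1\times L^2}\lesssim\sqrt t\,|h|$. We usually omit nonnegative powers of $t$.

A homogeneous matrix-valued polynomial is given by a tensor $\psi$. It has one leg for each factor, a row leg, and a column leg; the last two may be absent. A \emph{splitting} $(\mathcal A|\mathcal B)$ divides all legs into rows and columns, and $\|\psi\|_{\mathcal A|\mathcal B}$ is the resulting operator norm. If one side is empty, this is the Hilbert--Schmidt norm. Otherwise the splitting is \emph{proper}. We use three standard facts; see \cite[Section 2]{DNY} and \cite[Section 9.8]{Pis}.
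\begin{itemize}
\item The norms do not decrease if the entries are replaced by larger absolute values.
\item \emph{Merging.} Suppose that several tensors are contracted along legs that are oriented without a directed cycle. Then the norm of the result is at most the product of the norms of the factors, each split into incoming and outgoing legs.
\item \emph{Non-commutative Khintchine inequality.} For $2\le p<\infty$, the $L^p$-average of the Schatten $p$-norm of a matrix-valued Gaussian chaos is bounded, up to a constant, by the largest Schatten $p$-norm among the splittings of its tensor.
\end{itemize}
Our Hilbert--Schmidt norms are $O(N^C)$. Taking $p$ large, the last bound thus holds for operator norms, with $\lx$.

A \emph{static vertex} is a tensor bounded by $1_{n_1+\dots+n_4=0}\prod_j\om_{n_j}^{-1}$. If $n_1$ is restricted to scale $\ell$, then the first bound in \eqref{C1} gives
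\begin{equation}\label{eq:static}
\|\cdot\|_{1|234}\lx\ell^{-1},\qquad\|\cdot\|_{12|34}\lesssim\ell^{-1/2},\qquad\|\cdot\|_{HS}\lx\ell^{1/2}.
\end{equation}
In particular, every proper splitting has norm $\lx1$.

\subsection{The shifted Gaussian field}
Let $(W_s)_{0\le s\le1}$ be a standard Brownian motion in the above coordinates. Put $R_{4,s}=\E[R_4(W_1)\mid W_s]$ and
\[
W=W_1,\qquad Z=\int_0^1\nabla R_{4,s}(W_s)\,ds,\qquad U=W-Z .
\]
The cubic chaos $Z$ is given by a static vertex. In pointwise products we mean the first components of these pairs. We have
\begin{equation}\label{eq:U}
\|U\|_{\cC^{-1/2}}+\|\wick{U^2}\|_{\cC^{-1}}+\|\wick{U^3}-\wick{W^3}\|_{\cC^{-1}}\lx1,\qquad|\E R_4(U)+\E R_4(W)^2|\lx1 .
\end{equation}
Indeed, by \eqref{C1}, the $n$-th Fourier coefficients of $W$, $\wick{W^2}$, $Z$, and $\wick{W^2}Z$ have variances $\lx\om_n^{-2},\om_n^{-1},\om_n^{-4}$, and $\om_n^{-1}$. By translation invariance and hypercontractivity, they are $\lx1$ in $\cC^{-1/2},\cC^{-1},\cC^{1/2}$, and $\cC^{-1}$. The remaining products lose only logarithms. For the last bound, we use in addition that
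\[
\E[\nabla R_4(W)\cdot Z]=\E R_4(W)^2,\qquad\Big|\E\int\wick{W^2}Z^2\Big|\lesssim\sum_q\jb q^{-3}\lx1 .
\]
The norm bounds in \eqref{eq:U} carry a factor $\sqrt t$ for each field. They remain true if each factor is replaced by its image under a bounded Fourier multiplier acting on $(u,v/\om)$.

Let $\Psi$ be a homogeneous Wick polynomial of degree $d\le6$. Contract four of its legs with $-\nabla^4R_4$ and sum over the choices of these legs. We call the resulting Wick polynomial $\Psi^c$, and set $\Psi^c=0$ if $d<4$. If $\Psi$ is scalar and quartic, then $\Psi^c=-\E_\fg[\Psi R_4]$.

\begin{lemma}\label{lem:eval}
Consider the term of $(\Psi-\Psi^c)(U+h)$ in which $j$ given legs are evaluated at $h$. Assign each of these legs to the rows or the columns. Then the term is bounded by $Y|h|^j$ for all $h$, where
\[
Y\lx\max\|\psi\|_{\mathcal A|\mathcal B}
\]
and the maximum is over all splittings that extend this assignment. In particular, if $\Psi$ is scalar and $j\ge2$, only proper splittings are needed.
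\end{lemma}

\begin{proof}
Insert $U=W-Z$ and expand into Wiener chaoses. Each term is a network consisting of $\psi$ and some static vertices. Each vertex is attached to $\psi$ by its output leg. Its other three legs are free, paired with $\psi$, or paired with another vertex. Consider the connected components of the vertices after removing $\psi$. By the Khintchine inequality, we may fix an assignment of the free legs to rows and columns.

Suppose that a component has a free leg, say a row, at the vertex $p$. Orient all its connections with $\psi$ away from $\psi$. Order its vertices by decreasing distance from $p$, and orient the internal edges along this order. Every vertex now has an incoming and an outgoing leg. By \eqref{eq:static}, the component has norm $\lx1$. The case of a free column is symmetric.

Suppose next that a component has no free leg and at least two vertices. Order it in the same way, ending with adjacent vertices $p',p$. Every vertex except $p$ is split properly, and the outgoing legs of $p'$ are those shared with $p$. If there are one or two shared legs, restrict one of them to scale $\ell$. Then $p'$ gains $\ell^{-1/2}$, which cancels the Hilbert--Schmidt norm $\ell^{1/2}$ of $p$. If there are three, the component is a diagonal tensor with entries $\lx\om_n^{-2}$. In each case it has Hilbert--Schmidt norm $\lx1$.

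The only other component is a single vertex with all four legs attached to $\psi$. Since $d\le6$, there is at most one. The terms containing one add up to $\Psi^c(U+h)$, because $4\int_0^1s^3ds=1$. The merging estimate bounds all other terms.
\end{proof}

\subsection{From the shifted field to the solution}
Put
\[
\mathcal E(h)=|h|^2+t^{-1}\|h_u\|_{L^4}^4,
\]
where $h_u$ is the first component of $h$. We say that a bound holds \emph{at level $E$} if, with probability at least $3/4$, it holds at $x=U+h$ for all $h$ with $\mathcal E(h)\le E$.

\begin{lemma}\label{lem:tail}
Let $N$ be large and $E\ge N^\eps$. If a bound holds at level $E$, then the set $\mathcal N$ on which it fails satisfies $\nu_t^M(\mathcal N)\le e^{-cE}$.
\end{lemma}

\begin{proof}
We follow \cite{BG}. Assume that $\nu_t^M(\mathcal N)>0$. By F\"ollmer's representation \cite{Leh}, the conditioned measure $\nu_t^M(\cdot\mid\mathcal N)$ is the law of $x=W_1+\int_0^1\vartheta_sds$. Here $\vartheta$ is adapted, and $\frac12\E\int|\vartheta|^2$ is the relative entropy with respect to $\fg_t^M$. Therefore
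\[
-\log\nu_t^M(\mathcal N)=\E\Big[R_t(x)+\frac12\int_0^1|\vartheta_s|^2ds\Big]+a(t).
\]
Write $\vartheta_s=-\nabla R_{4,s}(W_s)+k_s$ and $h=\int k_sds$, so that $x=U+h$. The second chaos of $R_t$ is $\frac12\alpha\int\wick{u^2}$ with $|\alpha|\lesssim\log N$. By the martingale property, the cross term in $|\vartheta|^2$ cancels $\E[\nabla R_4(W)\cdot h]$. By \eqref{eq:U} and the choice of $a(t)$, the terms without $h$ are $\lx1$. The remaining terms are
\[
\E\Big[\frac12\int_0^1|k_s|^2ds+\frac1t\int\Big(\frac{h^4}4+Uh^3+\frac32\wick{U^2}h^2+(\wick{U^3}-\wick{W^3})h\Big)+\alpha\int\Big(Uh+\frac{h^2}2\Big)\Big].
\]
By duality and interpolation between $L^1$ and $W^{1,1}$,
\begin{equation}\label{eq:phys}
\Big|\int Uh^3\Big|\lx\|U\|_{\cC^{-1/2}}\|h\|_{H^1}^{1/2}\|h\|_4^{5/2},\qquad
\Big|\int\wick{U^2}h^2\Big|\lx\|\wick{U^2}\|_{\cC^{-1}}\|h\|_{H^1}\|h\|_2 .
\end{equation}
Apart from the terms with $|k_s|^2$ and $h^4$, every term is thus bounded by $Y(1+\mathcal E(h))^{7/8}$ with $Y\lx1$. Young's inequality gives
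\[
-\log\nu_t^M(\mathcal N)\ge c\,\E\mathcal E(h)-N^{\eps/2}.
\]
Since $U+h\in\mathcal N$ almost surely, we have $\mathcal E(h)>E$ with probability at least $3/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:master}(iv)]
Let $M_*=\max(M,M')$. For $t\ge t_0$, the covariances of $\fg_t^M$ and $\fg_t^{M'}$ are comparable. Their relative difference is $O(\om_n^{-1})$ and vanishes for $|n|_\infty>M_*$. Hence the two constants $a(t)$ differ by $\lx1$.

The logarithm of the ratio of the Gaussian densities is a constant $O(M_*)$ plus a diagonal Wick quadratic form with coefficients $O(\om_n^{-1})$. At $U$, this form is $\lx M_*^{1/2}$. Its gradient is $O(M_*^{1/2})$ in $L^2$ at $W$ and $\lx1$ at $Z$. At level $C'E$, the logarithm of the ratio is therefore $O(E)$. Lemma \ref{lem:tail} gives the claim.
\end{proof}

\begin{corollary}\label{cor:transfer}
Let $A\ge N^\eps$, and let $\tau$ be $A$-controlled. Let $\Phi$ be a vector-valued polynomial of degree at most six. Suppose that $\|\Phi\|\le\beta$ at a level $\sim A$, with respect to some $M\lesssim A$. Then
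\[
\|1_{t<\tau}\Phi(x_t)\|_{L^p}\lesssim_p\beta .
\]
\end{corollary}

\begin{proof}
Restricting $\Phi(U+\cdot)$ to lines shows that $\|\Phi\|\lesssim\beta(E/A)^3$ at every level $E\ge A$. By Lemma \ref{lem:tail}, this bound fails on a set of $\nu_t^M$-measure at most $e^{-cE}$. For $E\ge CA$, Proposition \ref{prop:master}(iv) gives the same conclusion, with a smaller $c$, for the measure that controls $\tau$. The bound therefore fails on $\{t<\tau\}$ with probability $\lesssim e^{A-cE}$. We sum over dyadic $E$.
\end{proof}

In particular, $|x_t|\le N^C$ and $|Q|\le N^Ct^{-1/2}$ in every $L^p$ before time $\tau$. By the equation, $x$ is $1/3$-H\"older continuous on $[0,\tau]$ with norm $N^C$. We can thus pass from fixed parameters to suprema over times, points, and $|\lambda|\le N^C$ by a grid of mesh $N^{-C}$. The loss is absorbed in $\lx$. For larger $\lambda$, the integrals in \eqref{R2} and \eqref{R3} are negligible by H\"older continuity. We use this reduction without further comment.

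\subsection{Normal forms}\label{sec:nf}
The measures $\fg_t^M$ solve the Fokker--Planck equation of the linear generator
\[
\cL_0=v\cdot\nabla_u-\Big(\om^2u+\frac{\Pi_Mu}{4t^2}\Big)\cdot\nabla_v+\Delta_v .
\]
This is checked directly on the covariances. Hence $\cD=\partial_t+\cL_0$ acts on Wick polynomials through the time derivative and the drift of their tensors. We have $\cL=\cL_0-\tilde b\cdot\nabla_v$, where
\[
\tilde b=\Pi_N\wick{u^3}+\Big(t\alpha-\frac{\Pi_M}{4t^2}\Big)u .
\]
For a family $F_s$ of Wick polynomials and a weight $\chi$, put
\[
G_t(x)=\int_t^\infty\chi(s,t)\,\wick{F_s(S(s-t)x)}\,ds,\qquad H=F+\cD G,
\]
with Wick ordering at time $t$. It\^o's formula gives
\begin{equation}\label{eq:ito}
\int_{t_1}^{t_2}F\,dt=G_{t_1}-G_{t_2}+\int_{t_1}^{t_2}\big(H-\tilde b\cdot\nabla_vG\big)dt+\sqrt2\int_{t_1}^{t_2}\nabla_vG\cdot dB .
\end{equation}
We use two weights.
\begin{itemize}
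\item If $M=0$ and $\chi=1_{s\le t_2}$, then $H=0$.
\item If $\chi=e^{-\Lambda(s-t)}$, then $H=\Lambda G-\wick{(4t^2)^{-1}\Pi_Mu\cdot\nabla_vG}$.
\end{itemize}
We estimate the martingale by the Burkholder--Davis--Gundy inequality. For matrices we use its non-commutative version \cite{PX}, in which the leg of $\nabla_v$ is placed among the rows or among the columns.

In our applications, $F$ is a single product of fields, which we call the \emph{first vertex}. Each factor has weight $\om_n^{-1}$ and oscillates like $e^{\pm is\om_n}$, so integration in $s$ produces a factor $\Xi$. The derivative $\nabla_v$ turns one factor into an internal leg of frequency $m$, again with weight $\om_m^{-1}$. In $\tilde b\cdot\nabla_vG$, this leg is attached either to the linear part of $\tilde b$ or to the \emph{second vertex} $\wick{u^3}$.

We expand $\tilde b\cdot\nabla_vG$ into Wick polynomials and then separate the contractions $\Psi^c$ of Lemma \ref{lem:eval}. This produces the following terms, as far as $G$ has enough legs.
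\begin{enumerate}[(T1)]
\item The Wick products, without any contraction.
\item The \emph{bubble}: one pairing between the two vertices.
\item The \emph{sunset}: two pairings.
\item The \emph{tadpoles}: one leg of the first vertex is paired with the linear part of $\tilde b$, or is joined by $\nabla^4R_4$ to all three legs of the second vertex. These have the form of a bubble with $q=0$ and an additional even weight $\lx1$.
\item $\nabla^4R_4$ joins two legs of each vertex.
\item $\nabla^4R_4$ joins three legs of the first vertex and one of the second.
\item The constants for quartic $G$: the Gaussian mean, and the contractions $\Psi^c$ of the quartic polynomials in (T1) and (T2).
\end{enumerate}

\begin{lemma}\label{lem:T1}
Every splitting of a tensor in (T1) has norm $\lx$ the largest norm of a splitting of the tensor of $\nabla_vG$.
\end{lemma}

\begin{proof}
The linear part of $\tilde b$ is a multiplier of size $\lx1$. The second vertex is bounded by $1_{m=n_4+n_5+n_6}(\om_{n_4}\om_{n_5}\om_{n_6})^{-1}$. By merging, it suffices to find an orientation of $m$ for which its norm is $\lx1$.

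If $n_4,n_5,n_6$ lie on one side, take $(m|456)$. Otherwise, let $n_4$ be alone on its side, at scale $\ell$, and let $L$ be the larger scale of $n_5,n_6$. The splitting $(m4|56)$ has norm $\lesssim(\ell/L)^{1/2}$, and $(4|m56)$ has norm $\lesssim L/\ell$. One of them is bounded.
\end{proof}

\section{Stochastic objects and random matrices}\label{sec:objects}

In this section $M=0$. We prove Proposition \ref{prop:master}(i) by showing that the constants in \eqref{R1}--\eqref{R3} are $\lx A^3$. By Lemma \ref{lem:eval} and Corollary \ref{cor:transfer}, it suffices to bound tensors.

The two polynomials in \eqref{R1}, evaluated at a point, have Hilbert--Schmidt norms $\lesssim K^{1/2}$ and $\lesssim J^{3/2}K^{-1/2}$ by \eqref{C1}. For the other conditions we use \eqref{eq:ito} with $\chi=1_{s\le t_2}$.

\subsection{The cubic object}
Let $\phi$ have Fourier coefficients bounded by one and supported at scale $\ell$. Both parts of \eqref{R2} follow from
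\begin{equation}\label{eq:force}
\Big\|1_{t_2<\tau}\int_{t_1}^{t_2}\jb{e^{-it(\lambda\pm\om)}\Delta_K(u_N),\phi}\,dt\Big\|_{L^p}\lx A^3\ell^{3/2}K^{-1/2}\jb{\lambda/\ell}^{1/2}.
\end{equation}
Let $F$ be the part of the integrand that comes from the Wick cubes. The frequencies of the legs determine the output frequency $k$. It therefore suffices to prove, for each fixed $k$, the Hilbert--Schmidt bound $K^{-1/2}\jb{\lambda/\ell}^{1/2}$ in $L^1_t$.

For $G$ and $\nabla_vG$ this is \eqref{C2}, and for (T1) it is Lemma \ref{lem:T1}.

In (T2), let $n_1$ be the free leg of the first vertex and let $q=k-n_1$. By Lemma \ref{lem:loops}(a), the loop is $\lx1/\jb q$. It is $\lx1/K$ unless $\jb{n_1}\sim K$. The squared norm is thus
\[
\lx K^{-2}\sum_{n_1}\om_{n_1}^{-2}\jb q^{-1}+K^{-2}\sum_q\jb q^{-3}\lx K^{-2}.
\]

All other terms are linear in the mode $k$, which has weight $1/\ell$. The tadpoles (T4) have coefficient $\lx\ell/K$ by Lemma \ref{lem:loops}(a).

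In (T5), let $q$ be the sum of the two contracted frequencies of the first vertex, and let $L$ be their larger scale. By \eqref{C1}, the coefficient is
\[
\lx\sum_L\sum_{|q|\lesssim L}\frac1{\jb q\,\om_{k-q}}\cdot\frac1{L\jb q}\lx\frac1K,
\]
since $\max(L,\om_{k-q})\gtrsim K$.

The coefficient of (T3) is $\int_t^{t_2}e^{i\mu s}\mathcal S_k\,ds$, with $|\mu|\lesssim|\lambda|+\ell$. It enters \eqref{eq:ito} with a minus sign. If $\ell\ll K$, Lemma \ref{lem:loops}(b) shows that it cancels the term $t^2(\gamma_K-\gamma_{K/2})u$ in $\Delta_K$. The error in $L^1_t$ is $\lx(\ell/K)^{1/2}\jb{\lambda/\ell}^{1/2}$. If $\ell\sim K$, both coefficients are $\lx1$. This proves \eqref{eq:force}.

\subsection{The linearized operator}
We now let $F$ be the matrix in \eqref{R3}. It has row frequency $k\sim\ell$, column frequency $k'\sim L$, and two factors of $u$ with $n+n'=k-k'$. The tensor of $G$ is bounded by
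\[
(\ell L)^{-1/2}\om_n^{-1}\om_{n'}^{-1}\,\Xi\,\big|1-1_{|k'+n|_\infty\le J}-1_{|k'+n'|_\infty\le J}\big| .
\]
Wick ordering $\sX_{K,J}$ leaves a diagonal matrix of norm $\lesssim J^3/L^3$. It is present only if $K\sim L$, and it is acceptable.

First suppose that $n$ and $n'$ lie on the same side. By \eqref{C1}, the squared norm of $(k|k'nn')$ is
\[
\lx\frac1{\ell L}\sum_{k'}\frac1{L_*\jb{k-k'}},
\]
where $L_*$ is the larger scale of $n,n'$. We have $L_*\gtrsim\jb{k-k'}$, and $L_*\sim K$ if $K\gg L$. The same computation applies to $(knn'|k')$. Both squared norms are therefore
\[
\lx\min(\ell,L)^{-1}\max(\ell,L)/K .
\]

The splitting $(kn|k'n')$ is block diagonal in $q=k'+n'$. For $|q|_\infty>J$, divide the rows and the columns according to unit intervals of their parts of $\Omega$. By \eqref{C1}, the squared weights of one such set of rows sum to $\lesssim1/\jb q$. If $K\gg\max(\ell,L)$, they sum to $\lesssim\ell/(K\jb q)$. The same holds for the columns, with $L$ in place of $\ell$. Schur's test over the intervals gives the norm $\lx J^{-1}\max(\ell,L)/K$.

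For $|q|_\infty\le J$, the entry vanishes unless $|k'+n|_\infty\le J$ as well. Then $K\sim\ell\sim L$, and each row and column has $O(J^3)$ entries of size $L^{-3}$. This completes the estimates for $G$, $\nabla_vG$, and (T1).

The cutoff is symmetric in $n$ and $n'$, so Lemma \ref{lem:loops}(a) applies to (T2) and (T4). For $\jb{k-k'}\sim J'$, the loop is $\lx1/J'$, and it is $\lx1/K$ if $K\gg L$. Without the loop, the tensor in (T2) is $(\ell L)^{-1/2}\om_{n_5}^{-1}\om_{n_6}^{-1}$. All its splittings have norm $\lesssim(\ell L)^{-1/2}J'$. This follows from \eqref{C1} and Schur's test, since $\om^{-2}$ sums to $O(J')$ over any ball of radius $J'$. Hence (T2) has norm
\[
\lx(\ell L)^{-1/2}\max(\ell,L)/K .
\]
The diagonal matrix (T4) satisfies the same bound. No other terms occur. This proves \eqref{R3} and Proposition \ref{prop:master}(i).

\subsection{Proof of Lemma \ref{lem:z}}
We prove moment bounds, with $N$ in the notation $\lx$ equal to the largest frequency involved. Summing over the dyadic parameters then gives the lemma.

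The matrix in \eqref{Z1} is Gaussian. By \eqref{C1}, its two splittings have squared norms
\[
(\ell L)^{-1}\sum_{k'}\om_{k-k'}^{-2}\Xi^2\lx\ell^{-2}\qquad\text{and}\qquad(\ell L)^{-1}\sum_k\om_{k-k'}^{-2}\Xi^2\lx L^{-2}.
\]
The Khintchine inequality gives \eqref{Z1}.

For $\cK_{ij}$, we expand into chaoses. In the random terms, we fix the output and input frequencies $k,k'$ at the cost of $J^C$. The operator is then given by a kernel in $(s,t)$. The term without pairings has, for each $(s,t)$, variance
\[
\lesssim\sum_{\ell_0<|m|_\infty\le K}\om_m^{-2}K^{-1}\om_m^{-1}\lx K^{-1}.
\]

One pairing produces a loop $\mathcal B$ as in Lemma \ref{lem:loops}(a), with total frequency $q$. It is multiplied by $\hat z(s,k-q)$ if $i=1$ and by $\hat z(t,q-k')$ if $j=1$. Unless $i=j=1$, we have $q\in\{k,k'\}$. Since $|\mathcal B|\lx1$ pointwise, the terms with $|q|>K^{1/3}$ have variance $\lx K^{-1/3}$.

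If $|q|\le K^{1/3}$, both frequencies in the loop are $\sim K$. Their range is symmetric, apart from a layer of width $|q|$ at $|m|_\infty=\ell_0$. By Lemma \ref{lem:loops}(a), $\mathcal B$ has norm $\lx\jb q/K$ on $L^2_t$. The sum over these $q$ is therefore $\lx J^CK^{-1/3}$. This proves \eqref{Z2}.

Two pairings occur only for $i=j=1$. In $9\cK_{11}$, they give the multiplier $\mathcal S_k(s,t)$ restricted to $|m|_\infty>\ell_0$. We apply Lemma \ref{lem:loops}(b) and note that
\[
\jb{\lambda/\om_k}^{-1/2}\min\big(1,(|\lambda|+J)/K\big)\lesssim J K^{-1/2}.
\]
This proves \eqref{Z3}.\qed

\section{Estimates for the work}\label{sec:work}

\subsection{Structure of the work}
For one mode, the covariance of $(\om z,\partial_tz)$ is
\begin{equation}\label{eq:cov}
t\,\mathrm{Id}+\frac{\sin t\om}\om\begin{pmatrix}-\cos t\om&\sin t\om\\\sin t\om&\cos t\om\end{pmatrix}.
\end{equation}
Inverting this matrix shows that $\zeta=v/t+\nabla_v\log g_t$ equals $t^{-2}y+\zeta''$, where
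\[
y=\frac{\sin t\om}\om\big(\cos(t\om)v+\om\sin(t\om)u\big),\qquad
\zeta''=\Big(\frac{\sin t\om}{t\om}\Big)^2\nabla_v\log g_t .
\]
On the range of $\Pi_M$, these formulas are replaced by $y=u/2$ and $\zeta''=0$. Along the free flow, $y$ is a free wave, so it can be treated like a factor of $u$. The coefficients of $\zeta''$ are $O(t^{-1/2}\jb{t\om_n}^{-2})$. Under $\fg_t^M$, the variables $\nabla_v\log g_t$ and $u$ are independent.

From the definition of $Q$,
\[
Q=\cD R+\dot a+\tilde b\cdot\nabla_v\log g_t .
\]
Its components in the fourth and second chaos are
\begin{gather*}
Q_4=Q'+Q'',\qquad Q'=t^{-2}\int\Big(\wick{u^3y}-\frac14\wick{u^4}\Big),\qquad Q''=\int\wick{u^3}\zeta'',\\
Q_2=\frac{\dot\alpha}2\int\wick{u^2}+t\alpha\int\wick{u\zeta}+\frac1{4t^3}\int\Pi_Mu\Big(v-\frac u{2t}\Big).
\end{gather*}
Since $R_4$ does not depend on $v$, Gaussian integration by parts gives $\E_\fg[Q_4R_4]=\frac12\frac d{dt}\E_\fg R_4^2$. By the choice of $a$, and since $(Q'')^c=0$,
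\begin{equation}\label{eq:Q}
Q=\big(Q'-(Q')^c\big)+Q''+Q_2 .
\end{equation}

Let $F$ be either $Q'$ or its part in which some frequency exceeds $K$. In the first case, we set $K=1$ in the bounds below. We use \eqref{eq:ito} with $\chi=e^{-\Lambda(s-t)}$. Gaussian integration by parts and It\^o's formula give
\begin{align*}
-\E_\fg[\tilde b\cdot\nabla_vG]&=\E_\fg[G(Q_4-\cD R_4)],\\
\frac d{dt}\E_\fg[GR_4]&=\E_\fg[(H-F)R_4+G\,\cD R_4].
\end{align*}
Hence the large constants in \eqref{eq:ito} cancel. With $Y=\tilde b\cdot\nabla_vG-\E_\fg[\tilde b\cdot\nabla_vG]$, we obtain
\begin{equation}\label{eq:workito}
\int_{t_1}^{t_2}(F-F^c)\,dt=-\big[G-G^c\big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\big(H-H^c-Y+\E_\fg[GQ_4]\big)dt+\sqrt2\int_{t_1}^{t_2}\nabla_vG\cdot dB .
\end{equation}

\subsection{Common estimates}\label{sec:common}
Put $\Lambda_t=\Lambda+1/t$. The amplitude $(t/s)^2e^{-\Lambda(s-t)}$ is monotone in $s$. The tensor of $G$ is therefore bounded by a static vertex times $(\Lambda_t+|\Omega|)^{-1}$, summed over signs. By \eqref{C2} and \eqref{eq:static},
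\begin{equation}\label{eq:G}
\|G\|_{HS}^2\lesssim\frac{\log N}{\Lambda_t},\qquad
\|G\|_{\mathrm{proper}}\lx\beta:=\min\big(\Lambda_t^{-1},(K\Lambda_t)^{-1/2}\big).
\end{equation}
For a splitting with a single leg $m$ on one side, the second bound holds even after multiplication by $\om_m$.

The tensor of $\nabla_vG$ has an additional factor $t^{-1/2}$, and $t^{-1/2}\Lambda_t^{-1/2}\le1$. In $Y$, this factor is absorbed by the factor $t^{3/2}$ in $\tilde b$. We also have $\|Q''\|_{HS}\lx t^{-1/2}$. Together with \eqref{C2}, this gives $|\E_\fg[GQ_4]|\lx1$.

We now estimate $Y(U+h)$ at level $E$, where $\Lambda\le E$. Let $j$ denote the degree in $h$.

\emph{The terms (T1).} Their Hilbert--Schmidt norms are $\lx\Lambda^{-1/2}$ by Lemma \ref{lem:T1}. We claim that their proper splittings are $\lx\beta$. This is clear for the linear part of $\tilde b$. If the three free legs of the first vertex are not all on one side, it follows from the proof of Lemma \ref{lem:T1}. Otherwise, put $m$ on the other side of the first vertex and move its weight $\om_m^{-1}$ to the second vertex. The second vertex is then a properly split static vertex, and the claim follows from \eqref{eq:G}. By Lemma \ref{lem:eval}, these terms contribute
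\begin{equation}\label{eq:T1}
\lx(E/\Lambda)^{1/2}\quad(j\le1),\qquad\lx\beta E^{j/2}\quad(j\ge2).
\end{equation}

\emph{The bubble (T2).} Let $q$ be the sum of the two free frequencies of the first vertex. By \eqref{C1}, and without any cancellation, the loop is $\lx\min(\Lambda^{-1},\jb q^{-1})$. The resulting quartic tensor has Hilbert--Schmidt norm $\lx\Lambda^{-1/2}$ and proper splittings $\lx\Lambda^{-1}$. Its terms with $j\le3$ are thus $\lx E^{3/2}/\Lambda$.

The term with $j=4$ satisfies the same bound. Indeed, the loop does not depend on the individual frequencies at the second vertex. That vertex therefore contributes $\|h_u^2\|_2\le(tE)^{1/2}$. The first vertex contributes $E/\Lambda$ by Sobolev embedding.

\emph{The terms (T3), (T5), and (T6).} By \eqref{C1} and \eqref{C2}, these are diagonal quadratic forms in two fields, with multipliers $\lx1$. At least one of the fields is $u$ itself, coming from the second vertex. Since $\|h_u\|_2\lesssim E^{1/4}$, they are $\lx E^{3/4}$.

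\emph{The terms (T4) and (T7).} The tadpoles are diagonal quadratic forms with multipliers $\lx1/\Lambda$, so they are $\lx E/\Lambda$. The Gaussian mean has been removed from $Y$. The other constants are $\lx1$, by \eqref{C2} and $\sum_q\jb q^{-3}\lx1$.

In summary, the terms (T2)--(T7) are
\begin{equation}\label{eq:rest}
\lx E^{3/4}+E^{3/2}/\Lambda .
\end{equation}

\subsection{High frequencies: proof of Proposition \ref{prop:master}(ii)}
Here $M=0$ and $\alpha=t\gamma_N$. We take $E=A$ and $\Lambda=A^{3/4}$, and subtract the formulas \eqref{eq:Q} for the truncations $N$ and $K$.

Both terms in $Q_2$ have Hilbert--Schmidt norm $\lx1$ and contain a factor $u$. As above, they are $\lx E^{3/4}$ at level $E$.

The difference of the terms $Q'$ is $F$. Since $K\ge A^{C_0}$, the quantity $\beta$ is smaller than any power of $A^{-1}$ that we need. By Lemma \ref{lem:eval} and \eqref{eq:G}--\eqref{eq:rest}, we have at level $E$
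\[
|H-H^c|=\Lambda|G-G^c|\lx(\Lambda E)^{1/2}=E^{7/8},\qquad|Y|\lx E^{3/4},\qquad|\nabla_vG|\lx1 .
\]
By Corollary \ref{cor:transfer} and \eqref{eq:workito}, the time integral of $F-F^c$ is $\lx A^{7/8}$.

It remains to treat the difference of the terms $Q''$. Each is $\lx t^{-1/2}A^2$, so the times $t\le A^{-10}$ contribute $\lx1$. For larger $t$, put $J=A^{100}$. The part containing $(1-\Pi_J)\zeta''$ has Hilbert--Schmidt norm $\lx t^{-1}J^{-1/2}$ and is negligible. The other part equals
\[
\jb{b_N(u)-b_K(u),\Pi_J\zeta''}-t^2(\gamma_N-\gamma_K)\jb{u,\Pi_J\zeta''}.
\]
The last term is estimated like $Q_2$. For the first term, we have the following bounds in every $L^p$, before time $\tau$:
\begin{itemize}
\item $\Pi_J(b_N-b_K)$ is $O(A^C)$ at each time;
\item its integral over any interval is $O(A^CK^{-1/2})$, by \eqref{eq:force};
\item the increments of $\Pi_J\zeta''$ are $O(A^C|t-t'|^{1/2})$, by the equation.
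\end{itemize}
Freezing $\zeta''$ on intervals of length $K^{-1/4}$ bounds the time integral by $A^CK^{-1/8}\le1$.

The total is $\lx A^{7/8}$, and Chebyshev's inequality proves (ii).\qed

\subsection{Large fields: proof of Proposition \ref{prop:master}(iii)}
Now $t\in[t_0,T]$, and we take $F=Q'$ and $E=\Lambda=M$. We show that, at level $E$,
\begin{equation}\label{eq:large}
|H-H^c|+M|G-G^c|+|Y|+|Q''|+|Q_2|\lesssim E\sqrt{\log N},\qquad|\nabla_vG|\lx E^{1/2}.
\end{equation}
The claim then follows from Corollary \ref{cor:transfer} and \eqref{eq:workito}. The drift is handled by Minkowski's inequality, so the grid argument loses a power of $N$ only in the boundary and martingale terms.

Since $E\gtrsim N^\eps$, any term that is $\lx E^{7/8}$ is acceptable. Terms of size $E$ must be estimated without such a loss. The bound on $\nabla_vG$ follows from \eqref{eq:G} and Lemma \ref{lem:eval}, by placing the legs evaluated at $h$ opposite to the leg of $\nabla_v$.

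Let $\varsigma=s-t$ be the time lag in $G$. Let $h'$ be any of the fields $u$, $y$, or $\zeta''$, evaluated on $S(\varsigma)h$. Then
\begin{equation}\label{eq:h}
\|h'\|_{H^1}\lesssim E^{1/2},\qquad\|h'\|_4\lesssim E^{1/4}(1+M\varsigma)^{1/4}.
\end{equation}
For the second bound we use $H^{3/4}\subset L^4$. The first component of $(S(\varsigma)-1)h$ has $H^{3/4}$-norm $\lesssim\varsigma^{1/4}E^{1/2}$. The frequencies above $M$ have $H^{3/4}$-norm $\lesssim M^{-1/4}E^{1/2}$. On the range of $\Pi_M$, we have $y=u/2$. This last point is the reason for modifying the Gaussian measure. Powers of $1+M\varsigma$ are absorbed by $e^{-M\varsigma}$, and we omit them.

\emph{The quartic terms $M(G-G^c)$ and $Q''$.} We go through the degrees $j$.
\begin{itemize}
\item For $j=0$, they are $\lx M^{1/2}$ by Lemma \ref{lem:eval}.
\item For $j=1$, the gradient at $W$ has $L^2$-norm $\lesssim(M\log N)^{1/2}$ by \eqref{eq:G}. It contributes $O(E\sqrt{\log N})$ with probability $0.99$. Replacing $W$ by $U$ costs $\lx E^{1/2}$ by \eqref{eq:U}.
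\item For $j=2,3$, they are $\lx E^{7/8}$ by \eqref{eq:phys} and \eqref{eq:h}.
\item For $j=4$, they are $O(E)$ by H\"older's inequality and \eqref{eq:h}.
\end{itemize}

\emph{The term $Y$ and the remaining part of $H$.} The latter has the same form as the linear part of (T1). For $j\le3$, both are $\lx E^{3/4}$ by \eqref{eq:T1} and \eqref{eq:rest}.

For $j\ge4$, we expand the product $\tilde b\cdot\nabla_vG$ directly. It is $M^{-1}$ times an average over $\varsigma$ of pairings of two Wick cubes. The pairing contains a multiplier bounded by $\mathsf m=\min(M^{-1},\om^{-1})$. Let $B_i$ denote any part of degree $i$ in $h$ of such a cube. Thus $B_1=\wick{U^2}h'$, $B_2=Uh'h'$, and $B_3=h'h'h'$. The linear part of $\tilde b$ satisfies the same estimate as $B_1$.

For $\sigma>0$, the paraproduct decomposition gives
\[
\|\mathsf m^\sigma(\phi f)\|_2\lx\|\phi\|_{\cC^{-\sigma}}\big(\|f\|_2+M^{-\sigma}\|f\|_{H^\sigma}\big).
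\]
We combine this with \eqref{eq:U}, \eqref{eq:h}, and $\|h'h'\|_{H^{1/2}}\lesssim E$. This gives
\[
\|\mathsf mB_1\|_2\lx E^{1/4},\qquad\|\mathsf m^{1/2}B_2\|_2\lx E^{1/2},\qquad\|B_3\|_2\lesssim E^{3/2}.
\]
Including the factor $M^{-1}$, the pairings of degrees $(2,2)$, $(2,3)$, and $(1,3)$ are $\lx1$, $E^{1/2}$, and $E^{3/4}$. The pairing of degrees $(3,3)$ is $\lesssim M^{-2}E^3=E$.

\emph{The quadratic term $Q_2$.} We have
\[
\alpha=t\gamma_N+\frac3t\sum_{|n|_\infty\le M}\frac{\sin(2t\om_n)}{2\om_n^3}.
\]
We claim that $|\dot\alpha|\lesssim M^{1/2}$. A dyadic shell of size $L$ is a union of boxes on which one coordinate is $\gtrsim L$. In another coordinate direction, $\om_n$ has second derivative $\sim1/L$. Van der Corput's second derivative test then bounds the sum of $\om_n^{-2}\cos(2t\om_n)$ over the shell by $O(L^{1/2})$. This proves the claim.

At level $E$, we have $|\int\wick{u^2}|\lesssim E^{1/2}$. Indeed, the term with $j=2$ is $\|h_u\|_2^2$, and the others are $\lx1+\|h_u\|_{H^{1/2}}\lesssim E^{3/8}$. The first term of $Q_2$ is therefore $O(E)$. The second is $\lx E^{3/4}$ as before. The third is a diagonal Wick quadratic form with coefficients $O(\om_n^{-1})$ on the range of $\Pi_M$. It is $O(E)$, as in the proof of Proposition \ref{prop:master}(iv).

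This proves \eqref{eq:large} and completes the proof of Proposition \ref{prop:master}.\qed

\end{document}
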